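\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{introthm}{Theorem}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Kthree}{\mathrm{K3}}
\DeclareMathOperator{\drop}{drop}
\DeclareMathOperator{\Van}{Van}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\NS}{NS}

\begin{document}

\title{The dimension of the moduli of irreducible symplectic manifolds}
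\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moduli spaces of polarised irreducible symplectic manifolds are open
subsets of orthogonal modular varieties of dimension $b_2-3$. All known
examples have $b_2\ge 7$, and it is a long-standing question whether smaller
values occur. We prove that no irreducible symplectic manifold of
sufficiently large dimension has $b_2=5$ or $b_2=6$. The proof applies to
manifolds with a Lagrangian fibration over projective space, and the recent
solutions of the SYZ conjecture and of the conjecture on the base reduce the
general case to this one.
\end{abstract}

\section{Introduction}

A lattice $L$ of signature $(2,m)$ determines a Hermitian domain $\cD_L$ of
type~IV, and an arithmetic group $\Gamma$ of isometries of $L$ determines an
$m$-dimensional modular variety
$$
\cF_L(\Gamma)=\Gamma\backslash\cD_L .
$$
Gritsenko, Hulek and Sankaran \cite{GHS1} developed the birational geometry of
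these varieties in order to study the moduli of $\Kthree$ surfaces, where
$m=19$. In \cite{GHS2} they applied it to irreducible symplectic manifolds.
These are the simply connected compact K\"ahler manifolds $X$ for which
$H^0(X,\Omega^2)$ is spanned by a symplectic form. By the Torelli theorem
\cite{Ve}, each component of a moduli space of polarised manifolds of this kind
is open in some $\cF_L(\Gamma)$, with $m=b_2(X)-3$. Behind this theory lies
the question of which modular varieties are moduli spaces in this way.

In dimension greater than $2$, four kinds of example are known. Beauville's
two series \cite{Be}, the Hilbert schemes of $\Kthree$ surfaces and the
generalised Kummer varieties, have $b_2=23$ and $b_2=7$. O'Grady's examples,
of dimensions $6$ and $10$, have $b_2=8$ and $b_2=24$.

The known restrictions mostly concern large $b_2$. Guan \cite{Gu} showed that
a fourfold has $b_2\le 8$ or $b_2=23$. Upper bounds in higher dimension have
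recently been obtained in \cite{FWZ} and \cite{HD}, by restricting a
Lagrangian fibration to a line in its base. Here we consider small $b_2$.

\begin{introthm}\label{main}
There is an integer $n_0$ such that no irreducible symplectic manifold of
dimension $2n\ge 2n_0$ has $b_2=5$ or $b_2=6$.
\end{introthm}

Thus in large dimension no modular surface or threefold is a moduli space of
polarised irreducible symplectic manifolds. The generalised Kummer varieties
show that the next value, $b_2=7$, cannot be excluded.

If $b_2(X)\ge5$ then the Beauville--Bogomolov form is isotropic, so some
projective deformation of $X$ has a non-trivial nef isotropic line bundle. By
the SYZ theorem (\cite{EM}, \cite{OA1}) this bundle defines a Lagrangian
fibration, and by \cite{OA2}, which extends \cite{Hw}, the base is $\PP^n$.
These three recent preprints are used only to deduce Theorem~\ref{main} from
the following statement.

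\begin{introthm}\label{fibred}
There is an integer $n_0$ with the following property. If an irreducible
symplectic manifold $X$ with $b_2(X)\ge5$ has a Lagrangian fibration over
$\PP^n$, and $n\ge n_0$, then $b_2(X)\ge 7$.
\end{introthm}

We do not compute $n_0$, and we prove nothing about $b_2=3$ or $4$.

We show that the fibres are isogenous to Jacobians or Prym varieties, up to a
constant factor, of curves on a $\Kthree$ or abelian surface. The idea of
recovering such a surface from the Radon transform of the variation of Hodge
structure appears in a report by Engel and Marquand \cite{EMq} on the
classification problem, whose main statement they deliberately refrain from
calling a theorem. Finding the surface is not enough, because singular
symplectic varieties with small $b_2$ arise in just this way from singular
$\Kthree$ surfaces and from surfaces with an involution. Relative Prym
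varieties are known to be singular in many cases (\cite{MT}, \cite{ASF}). We
have to show that no twist of any isogenous fibration is smooth.

The paper is arranged as follows. In Section~\ref{fibrations} we collect the
properties of a very general Lagrangian fibration, and we derive a condition
on vanishing cycles from the smoothness of $X$.

In Section~\ref{lines} we study the sections of the fibration over lines. They
have finite monodromy, and for large $n$ some of them sweep out a curve in
each fibre.

In Section~\ref{surface} we show that these curves form a linear system on a
$\Kthree$ or abelian surface, possibly with an involution.

Sections~\ref{jacobian} and~\ref{prym} treat the cases without and with an
involution. In each case we construct a singular curve that violates the
condition on vanishing cycles.

\section{Lagrangian fibrations}\label{fibrations}

Throughout, $n$ is large, $b_2(X)\ge5$, and $\pi\colon X\to B=\PP^n$ is a
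Lagrangian fibration. We put $\eta=\pi^*\cO(1)$. The fibration is
equidimensional \cite{Ma1}, and it deforms wherever $\eta$ does \cite{Ma3}. So
we may assume that $X$ is projective of Picard rank~$2$ and has very general
period. Its rational transcendental lattice $T$ has rank $b_2-2\ge3$. It
contains no Hodge classes, and its Hodge endomorphisms are scalars.

Let $\Delta\subset B$ be the discriminant. Over $B\setminus\Delta$ we have the
variation of Hodge structure $\cV=R^1\pi_*\QQ$, the lattice
$\Lambda=H_1(X_x,\ZZ)$ and the abelian scheme $\cA$ with that lattice. For a
linear map $g$ we write $\drop(g)=\rank(g-1)$. We use the following results.

\begin{itemize}
\item[(F1)] $R^i\pi_*\cO_X\cong\Omega^i_B$, and the restriction of
$H^2(X,\QQ)$ to a smooth fibre has rank~$1$ (\cite{Ma2}, \cite{Ma3}).
\item[(F2)] There are no multiple fibres in codimension~$1$, and $\eta$ is
primitive (\cite{KV1}, \cite{KV2}, \cite{Ki2}).
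\item[(F3)] The period map of $\cV$ is constant or generically finite
\cite{Ba}.
\item[(F4)] Suppose the general fibre over a component of $\Delta$ is reduced,
with local monodromy $g$. Then either $g$ is unipotent of drop~$1$, or the
fibre has Kodaira type II, III or IV, and $g$ has drop~$2$ and order $6$, $4$
or~$3$, with a pair of non-real eigenvalues (\cite{HO}; see also \cite{FWZ}).
The smooth locus of the fibre is a torsor under the N\'eron model \cite{Ki1}.
So its components form a torsor under the torsion subgroup $\Phi$ of
$\Lambda/(g-1)\Lambda$.
\end{itemize}

The class of a divisor that does not dominate $B$ is orthogonal to $\eta$. It
is therefore an integral multiple of $\eta$, and the divisor is a pull-back.
Hence
\begin{equation}\label{prime}
\text{the pull-back of a prime divisor of $B$ is reduced and irreducible.}
\end{equation}
So (F4) applies to every component of $\Delta$. The starred Kodaira types are
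distinguished from those in (F4) by the eigenvalue of $g$ on the limit Hodge
bundle. They therefore do not occur in any fibration isogenous to $\pi$.

\begin{lemma}\label{irreducible}
We have $IH^1(B,\cV)=T$. The connected algebraic monodromy group of $\cV$ acts
irreducibly on $\cV_\CC$ and contains $-1$. For very general $x$, the Hodge
endomorphisms of $\cV_x$ are scalars, and $\cV$ has no invariants on any line
through~$x$.
\end{lemma}
\begin{proof}
The first claim follows from the decomposition theorem, (F1) and
(\ref{prime}). In particular some local monodromy is non-trivial. By (F1),
$\cV$ is irreducible as a rational variation of Hodge structure, so all
constituents of the local system $\cV_\CC$ have the same multiplicity. By (F4)
this multiplicity is~$1$. The endomorphisms of $\cV$ therefore form a number
field, of Hodge type $(0,0)$. It acts on $T$, so it is $\QQ$. Thus $\cV_\CC$
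is irreducible. In particular the monodromy is infinite and the period map is
not constant.

The monodromy group is generated by elements of drop at most $2$ without the
eigenvalue $-1$. The isotypic components for the connected monodromy group
have dimension at least $2$, so no such element can move one. Hence there is
only one, say $V'\otimes V''$, where the connected group acts irreducibly on
$V'$ and trivially on $V''$. A generator that is not scalar on $V''$ would
have a double eigenvalue different from $1$, which (F4) excludes. So
$\dim V''=1$.

The connected monodromy group is normal in the generic Hodge group. Being
irreducible, it is equal to that group, and so it contains $-1$. A very
general fibre of $\cA$ is simple. If $\cV$ had invariants on a line through it
then $\cV$ would be constant on that line, contrary to (F3).
\end{proof}

\subsection{Vanishing cycles}

For a monodromy transformation $g$, put
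$\Lambda(g)=\Lambda\cap(g-1)\Lambda_\QQ$. If $U$ is $B$ or a ball in $B$, let
$\Van_U$ be the sum of the $\Lambda(g)$, where $g$ runs through the meridians
of $\Delta$ in $U$. Part (ii) of the next result is our test for smoothness.

\begin{proposition}\label{test}
{\rm (i)} $\Van_B=\Lambda$.

{\rm (ii)} Let $U$ be a ball, and let $g$ be the monodromy around the centre
of a holomorphic arc in $U$ that is not contained in $\Delta$. If $g$ is
unipotent then $\Lambda(g)\subset\Van_U$.
\end{proposition}
\begin{proof}
Let $\varphi\colon\Lambda/\Van_U\to M$ be a homomorphism. Over a small
neighbourhood $U'$ of a general point of $\Delta$ there is a section of $\pi$.
So $\Lambda\to H_1(\pi^{-1}U',\ZZ)$ is surjective, and by the local invariant
cycle theorem its kernel lies in $\Van_U$. Thus $\varphi$ defines a section of
$R^1\pi_*M$ over the complement $U^0\subset U$ of an analytic set of
codimension~$2$. Removing this set and its preimage does not change cohomology
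in degrees at most~$2$, because $X$ is smooth and $\pi$ is equidimensional. We
get an exact sequence
$$
H^1(\pi^{-1}U,M)\to H^0(U^0,R^1\pi_*M)\to H^2(U,M)\to H^2(\pi^{-1}U,M).
$$
If $U=B$ and $M=\ZZ/p$ then the first group is zero, and the last map is
injective by (F2). This proves~(i).

If $U$ is a ball then $H^2(U,M)=0$. Taking $\varphi$ to be the identity, we
see that the kernel of $\Lambda\to H_1(\pi^{-1}U,\ZZ)$ lies in $\Van_U$. After
a base change, which does not alter $\Lambda(g)$, the arc lifts to $X$. For
$\lambda\in\Lambda(g)$, the formula $t\mapsto\frac{\log t}{2\pi i}\lambda$
defines a section of $\cA$ over the punctured arc. It is meromorphic at the
centre, since it is a cocharacter of the torus in the uniformisation of this
semistable family. Translating our lift by it gives a second lift, which
extends over the centre by properness. The boundary loops of both lifts are
null in $\pi^{-1}U$, and they differ by $\lambda$. This proves~(ii).
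\end{proof}

Let $l$ be a general line, $l^\circ=l\setminus\Delta$ and $X_l=\pi^{-1}(l)$.
By a \emph{topological section} we mean a continuous section of $X_l\to l$
that is holomorphic near $l\cap\Delta$. The obstruction to the existence of
one lies in $\Lambda/\Van_B$, so topological sections exist. Two of them
differ by a class $s-s'\in H^1(l^\circ,\Lambda)$. Its restriction to a small
circle around a point of $\Delta$ is the element of $\Phi$ that takes the
component met by $s'$ to the component met by $s$.

Modulo torsion, the topological sections lie in an affine space under
$IH^1(l,\cV)$. As $l$ moves, monodromy acts on this affine space. The action
has a fixed point $s_0$, because the monodromy on $H_2(X_l,\QQ)$ is
semisimple.

\subsection{The Radon transform}

We use the Radon transform in the following form \cite{Br}. Modulo constant
sheaves it is an equivalence between perverse sheaves on a projective space
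$\PP$ and on its dual $\PP^\vee$, and its square is the identity. It preserves
the projectivised characteristic cycle, under the identification
$\PP T^*\PP=\PP T^*\PP^\vee$. The general stalk of the transform is the
variable cohomology of a hyperplane section. For the intersection complex of a
local system on an open subset of $\PP$, the multiplicity in the
characteristic cycle of the conormal variety of a divisor is the drop of the
local monodromy.

\section{Sections over lines}\label{lines}

Since $\Omega^1_B|_l=\cO(-2)\oplus\cO(-1)^{n-1}$, it follows from (F1) that
$h^{2,0}(X_l)=1$. Hence
$$
IH^1(l,\cV)=T\oplus R,
$$
where the variable part $R$ is of type $(1,1)$. As $l$ moves, $R$ forms a
local system $\cR$ preserving a definite lattice, so its monodromy group $G$
is \emph{finite}. By the Lefschetz theorem on $(1,1)$-classes, $R$ is the
Mordell--Weil group of $\cA|_l$ tensored with $\QQ$. For $r$ in a suitable
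$G$-stable lattice in $R$ we write $s_r$ for the corresponding section.

Let $\PP_x\cong\PP^{n-1}$ be the space of lines through a very general point
$x$. The monodromy group of $\cR$ on $\PP_x$ is normal in $G$. The quotient
defines a cover of $B$ that is unramified in codimension~$1$, so it is
trivial. Hence $\cR$ has monodromy $G$ on a general pencil of lines, and also
on the dual $P^\vee$ of a general plane $P\subset B$. On $P^\vee$ it is the
Radon transform of $\cV|_P$.

\begin{lemma}\label{small}
The representation $R_\CC$ is irreducible and non-trivial. Along any curve in
$P^\vee$ other than a line, the local monodromy of $\cR$ has drop at most~$2$.
If $G$ is not abelian then it contains an element $g\ne1$ with
$\drop(g)\le4$.
\end{lemma}
\begin{proof}
Project $\Bl_xP$ to the pencil of lines through $x$. By
Lemma~\ref{irreducible} the only non-zero direct image of the intersection
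complex of $\cV$ is the first one. So
$\cV_x\subset IH^2(\Bl_xP,\cV)=IH^1(\PP^1,\cR)$, and $R\ne0$. The first two
claims now follow from the properties of the Radon transform and (F4). For the
same reason, every point of $P^\vee$ has multiplicity at most $2$ in the
characteristic cycle of $\cR$.

For the last claim we may assume that $\cR$ is branched only along lines. A
neighbourhood of one of these lines contains a general line, so it carries the
whole monodromy. If the local monodromy groups at all the multiple points were
abelian, every meridian would therefore be central in $G$. So one of these
local groups is not abelian. It is generated by meridians $g_1,\dots,g_k$
whose product $c$ is central in it.

Let $V$ be an irreducible constituent of $R_\CC$ for this group, with
$\dim V>1$, and put $d_i=\drop(g_i|_V)$. The contribution of $V$ to the
multiplicity of the point is $\sum d_i-\dim V-h^1$, where $h^1$ is the
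dimension of the local $IH^1$. If $c|_V=1$ then $h^1=\sum d_i-2\dim V$, and
the contribution is $\dim V$. Otherwise $h^1=0$. Any $k-1$ of the $g_i$
generate the group modulo $c$, so they have no common fixed vector and
$\sum_{i\ne j}d_i\ge\dim V$. In both cases the contribution is at least $d_j$,
for every $j$. So each $g_j$ has drop at most $2$ on the sum of all such $V$,
and a non-trivial commutator $[g_i,g_j]$ has drop at most~$4$ on $R$.
\end{proof}

Let $W\to\PP_x$ be the normal Galois cover with group $G$, and let $h$ be the
pull-back of the hyperplane class. Evaluating $s_r$ at $x$ gives a map
$$
a_r\colon W\longrightarrow\cA_x .
$$
It is a morphism. Indeed, a rational section of an abelian scheme over a
smooth base is regular. So every limit value of $a_r$ at a point over a line
$l_0$ is the value at $x$ of a section over $l_0\setminus\Delta$. By
Lemma~\ref{irreducible} there are only countably many such sections, and $W$
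is normal.

For $\alpha\in\cV_x$ put $\alpha_r=a_r^*\alpha$, and extend this
$\CC$-bilinearly. If $a_r$ is constant for very general $x$ then $r$ is
$G$-invariant, so $r=0$. Every Hodge substructure of $R\otimes\cV_x$ has the
form $R'\otimes\cV_x$. Hence $R\otimes\cV_x$ injects into $H^1(W,\QQ)$.

We compute in the image $\bar H^*$ of $H^*(W,\CC)$ in the cohomology of a
resolution. It is a ring, and it embeds in $IH^*(W)$, where $h$ satisfies the
hard Lefschetz theorem.

\begin{lemma}\label{multone}
Let $\Psi\colon R_\CC\otimes\cV_{x,\CC}^{\otimes3}\to\bar H^3$ be the map
obtained from a $G$-equivariant map $R_\CC\to R_\CC^{\otimes3}$ by taking cup
products. Then $\Psi(r\otimes\theta)=h\cdot\psi(\theta)_r$ for some linear map
$\psi\colon\cV_{x,\CC}^{\otimes3}\to\cV_{x,\CC}$.
\end{lemma}
\begin{proof}
The decomposition theorem for $\Bl_xB\to\PP_x$ gives an inclusion
$$
\Hom_G(R,IH^3(W))=IH^3(\PP_x,\cR)\subset IH^4(\Bl_xB,\cV)
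=IH^4(B,\cV)\oplus\cV_x
$$
of local systems in the variable $x$. The first summand is constant. By hard
Lefschetz, the maps $r\mapsto h\gamma_r$ already form a copy of $\cV_x$ on the
left. Finally, $\cV^{\otimes3}$ has no constant quotient, because the
algebraic monodromy group contains $-1$.
\end{proof}

\begin{lemma}\label{lowrank}
Suppose that $R_\CC$ is induced from a representation $R_1$ of a subgroup
$G_1$. Suppose also that, for some non-zero $\alpha\in\cV_x^{1,0}$, the forms
$\alpha_r$ with $r\in R_1$ span a space of dimension at most $n-3$ at each
point. Then $a_r(W)$ is a curve for some $r\in R$.
\end{lemma}
\begin{proof}
Let $e$ run through an orthonormal basis of $R_1$. The semipositive form
$\xi=i\sum_e\alpha_e\wedge\overline{\alpha_e}$ is $G_1$-invariant, and
$\xi^{n-2}=0$. By Frobenius reciprocity and Lemma~\ref{multone}, there is an
endomorphism $A$ of $\cV_x^{1,0}$ such that
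$$
\xi\gamma_r=h\,(A\gamma)_r\qquad(r\in R_1).
$$
Then $h^{n-2}(A^{n-2}\gamma)_r=0$, so $A$ is nilpotent. For the positive
definite Hermitian form
$\langle\gamma,\gamma'\rangle=\sum_e\int i\gamma_e\wedge\overline{\gamma'_e}\,h^{n-2}$
we have
$$
\langle A\gamma,\gamma'\rangle
=\sum_e\int\xi\wedge i\gamma_e\wedge\overline{\gamma'_e}\,h^{n-3}.
$$
So $A$ is self-adjoint, and hence zero. For $\gamma'=\gamma$ the integrand is
non-negative, so $\alpha_e\wedge\gamma_{e'}=0$ for all $e$, $e'$ and $\gamma$.
By the Castelnuovo--de~Franchis theorem all these forms come from one curve.
The first cohomology of this curve meets $R\otimes\cV_x$ in a non-zero Hodge
structure $R'\otimes\cV_x$, and any non-zero lattice vector of $R'$ will do.
\end{proof}

We need the following consequence of \cite[Theorem~7.1]{GS}. Consider a
primitive, tensor-indecomposable, irreducible complex projective
representation of a finite group, of sufficiently large degree. If some
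non-scalar element has an eigenspace of codimension at most $4$, then the
projective image is an alternating or symmetric group acting on
$\{z\in\CC^k\mid\sum z_j=0\}$.

\begin{proposition}\label{curve}
For some $r\in R$ the image $a_r(W)$ is a curve.
\end{proposition}
\begin{proof}
Write $R_\CC$ as induced from a primitive representation $R_1$ of $G_1$. By
Lemma~\ref{lowrank} we may assume that $\dim R_1>n-3$. The element $g$ of
Lemma~\ref{small} then preserves all the translates of $R_1$, and we may
assume that it acts non-trivially on $R_1$. Write $R_1=R'\otimes R''$
projectively, where $R'$ is tensor-indecomposable and $g$ is not scalar on
$R'$. If the largest eigenspace of $g$ on $R'$ has codimension $\nu$ then
$\nu\dim R''\le4$. So $R'$ is the deleted permutation module, $R''$ is a
linear representation, and $\dim R''\le4$.

Let $\epsilon_j\in R'$ be the projections of the basis vectors of $\CC^k$, and
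let $e$ run through an orthonormal basis of $R''$. Write $\gamma_{j,e}$ for
$\gamma_{\epsilon_j\otimes e}$. Fix a non-zero $\alpha\in\cV_x^{1,0}$ and put
$\xi_j=i\sum_e\alpha_{j,e}\wedge\overline{\alpha_{j,e}}$, so that
$\xi_j^5=0$. By Lemma~\ref{multone} there is an endomorphism $A$ of
$\cV_x^{1,0}$ such that
\begin{equation}\label{indep}
\xi_j\gamma_{j,e}-h\,(A\gamma)_{j,e}\quad\text{is independent of $j$.}
\end{equation}
Multiply by $i\overline{\gamma'_{j,e}}\,h^{n-3}$, integrate, and sum over $j$
and $e$. Since $\sum_j\epsilon_j=0$, we find as before that $A$ is
self-adjoint. If $A=0$ then all $\alpha_{1,e}\wedge\gamma_{1,e'}$ vanish, and
we finish as before.

Otherwise choose $\gamma\ne0$ with $A\gamma=b\gamma$ and $b\ne0$. Let $\omega$
be a non-zero wedge product of as many of the forms $\gamma_{1,e}$ as
possible. By (\ref{indep}), $(\xi_j-bh)\,\omega\gamma_{j,e}=0$ for every $j$.
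Hence $h^5\omega\gamma_{j,e}=0$, and so the holomorphic form
$\omega\wedge\gamma_{j,e}$ is zero. The forms $\gamma_r$ with $r\in R_1$
therefore span at most $4$ dimensions at each point, and Lemma~\ref{lowrank}
applies to~$\gamma$.
\end{proof}

\section{The dual surface}\label{surface}

We obtain a surface as the leaf space of a null foliation. For fibrations by
Jacobians this construction is due to Hurtubise \cite{Hu} and Sawon \cite{Sa}.

\begin{proposition}\label{dualsurface}
There are a non-degenerate surface $Y\subset B^\vee$ and an irreducible
complex local system $\cU$ with finite monodromy on an open subset of $Y$ such
that $\cV_\CC$ is the Radon transform of the intersection complex of~$\cU$.
\end{proposition}
\begin{proof}
Take $r$ as in Proposition~\ref{curve}. The sections $s_r$ sweep out a family
of curves $\cC\subset\cA$, of dimension $n+1$. There is a generically finite
map $X\dashrightarrow\cA$ that is an isogeny on fibres. The trace of the
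symplectic form is a symplectic form on $\cA$ which is regular on every smooth
projective model. It identifies the vertical tangent spaces with the cotangent
spaces of $B$. Its restriction to $\cC$ is non-zero, since $\dim\cC>n$, so its
kernel has rank at most $n-1$. The sections $s_r$ are rational curves covering
$\cC$, so they are tangent to this kernel.

At a general point $c\in\cC$ over $x$, the vertical tangent line of $\cC$
defines a hyperplane $p(c)\subset B$ through $x$. Every section $s_r$ through
$c$ lies over a line in $p(c)$. These sections form a family of dimension
$n-2$, so every general line of $p(c)$ through $x$ occurs. Hence the kernel
has rank $n-1$, and its leaf through $c$ is algebraic and birational to
$p(c)$. So the leaves are parametrised by a surface $S'$ with a map
$p\colon S'\dashrightarrow B^\vee$, and $\cC$ is birational to the family of
pull-backs of hyperplanes to $S'$.

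On $\cC_x$ the map $p$ is the Gauss map. Its image spans the hyperplane
$x^\perp$, because $\cC_x$ generates $\cA_x$. So $Y=\overline{p(S')}$ is a
non-degenerate surface. Finally, $\cV_x$ embeds in the first cohomology of the
normalisation of $\cC_x$. As $\cV_\CC$ is irreducible, it is the transform of
one of the constituents of $p_*\CC$.
\end{proof}

It follows that $\cU\cong\overline{\cU}$. The decomposition theorem for the
incidence variety shows that $T_\CC$ is the primitive part of $IH^2(Y,\cU)$.
By Radon inversion, $\cR_\CC|_{P^\vee}$ is the non-constant part of $q_*\cU$,
where $q\colon Y\to P^\vee$ is the linear projection.

Let $S$ be a smooth equivariant model of the smallest Galois cover of $Y$ that
trivialises $\cU$, and let $H$ be the pull-back of $\cO(1)$. A subscript $\cU$
will denote the multiplicity space of $\cU$. The space $H^0(K_S)_\cU$ is
spanned by one element $\sigma$. The residue sequence and
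Kawamata--Viehweg vanishing give $h^0(K_S+H)_\cU=n+1$. Therefore
\begin{equation}\label{adjoint}
H^0(K_S+H)_\cU=\sigma\cdot H^0(B^\vee,\cO(1)).
\end{equation}

\begin{lemma}\label{mult}
Every point $y$ of the normalisation $\widetilde Y$ of $Y$ has multiplicity at
most~$4$. In particular $Y$ is not a cone.
\end{lemma}
\begin{proof}
Let $M$ be the moving part of the system of hyperplanes through the image of
$y$. After blowing up $S$ we may assume that it is free. For $N=H$ or $M$, let
$C_N$ be a general member. Since $\cU\cong\overline\cU$,
$$
\chi(K_S+N)_\cU=\chi(K_S)_\cU-\tfrac12e(C_N)_\cU ,
$$
where $e$ is the topological Euler characteristic. If $N$ is big there is no
higher cohomology. If $M$ is not big then $Y$ is a cone. In that case
$H^1(K_S+M)_\cU$ can be non-zero only if $\cU$ is trivial on the rulings,
which would make $S$ ruled. Now $h^0(K_S+M)_\cU\ge n$, so
$e(C_M)_\cU-e(C_H)_\cU\le2$.

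These Euler characteristics are those of the direct image of $\cU$ on the
normalised hyperplane sections of $Y$. Their difference is a sum of
non-negative local terms at the base points. Let $\mu$ be the Milnor number at
$y$ of a general section through $y$. It is at least the multiplicity
minus~$1$ \cite{BG}. The Milnor fibre contributes at most $(1-\mu)\rank\cU$ to
$e(C_H)_\cU$, and the discs that replace it contribute at least $0$ to
$e(C_M)_\cU$. Hence $\mu\le3$. The vertex of a cone would have multiplicity
$\deg Y\ge n-1$.
\end{proof}

\begin{lemma}\label{rankone}
The local system $\cU$ has rank~$1$.
\end{lemma}
\begin{proof}
The cover $\widetilde Y\to P^\vee$ is ramified over some curve that is not a
line. If the dual variety $Y^\vee$ is a hypersurface, we take the dual curve
of $Y^\vee\cap P$. Otherwise $Y$ is the tangent surface of a curve, and we
take the projection of that curve. The drop of $q_*\cU$ there is at most $2$,
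by Lemma~\ref{small}. If $\rank\cU\ge2$, this forces the rank to be $2$, the
ramification to be simple, and $\cU$ to be unramified along it. A general
tangent line to the branch curve then pulls back to a curve with an ordinary
node. So $\cV$ has unipotent monodromy of drop $2$ along the dual curve,
contrary to (F4).
\end{proof}

Thus either $\cU$ is trivial and $S\to Y$ is birational, or $Y$ is birational
to the quotient of $S$ by an involution $\iota$ with $\iota^*\sigma=-\sigma$.

\begin{theorem}\label{K3ab}
The minimal model of $S$ is a $\Kthree$ or abelian surface, and $H$ descends
to it.
\end{theorem}
\begin{proof}
It is enough to prove that $K_SH=0$. Suppose that $\sigma$ vanishes on an
irreducible curve $N$ with $HN>0$. Let $\zeta$ be the orbit of a general point
$y\in N$. It consists of $k=1$ or $2$ points. Invariant $2$-forms vanish on
any curve fixed by $\iota$. So by (\ref{adjoint}) all sections of $K_S+H$
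vanish at $y$ if $k=1$, and all are invariant on $\zeta$ if $k=2$. This gives
a locally free extension
$$
0\longrightarrow\cO_S\stackrel{s}{\longrightarrow}\cE\longrightarrow
I_\zeta(H)\longrightarrow0 .
$$
Since $H^2\ge n-1$, Reider's argument \cite{Re} shows that $\cE$ is
destabilised by $\cO(H-E)$, where $E$ is effective, contains $\zeta$, and
satisfies $HE-k\le E^2\le0$.

A general hyperplane through the image of $y$ contains $\zeta$ but no
component of $E$. So $HE=k$ and $E^2=0$, and this hyperplane cuts out exactly
$\zeta$ on $E$. Comparing second Chern classes, we see that
$\cE/\cO(H-E)=\cO(E)$. So $s|_E$ is a section of $\cO_E(H-E)$, again with zero
scheme $\zeta$. Therefore $\cO_E(E)\cong\cO_E$, and $E$ is nef. If $k=2$ then
the extension class is anti-invariant. So $\cE$ is equivariant with $s$
invariant, and $\det\cE$ is $H$ twisted by the sign character. In that case
$E$ is invariant and our trivialisation of $\cO_E(E)$ is
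\emph{anti-invariant}.

We claim that $E$ is a sum of fibres of a morphism to a curve. By the Hodge
index theorem, any two divisors $E$ obtained in this way are orthogonal. We
may assume that the maximal ideal of each point of $\widetilde Y$ to which a
curve is contracted defines a divisor $\Xi$ on $S$. By Lemma~\ref{mult},
$\Xi^2\ge-8$. The Hodge index theorem gives $(E\Xi)^2\le32/H^2$, so $E$ is
orthogonal to all contracted curves.

If $E$ does not contain $N$, then its component through $y$ moves with $y$,
and the claim follows. If this happens for no choice of $N$, then $E$ is
orthogonal to every component of the divisor of $\sigma$, so $K_SE=E^2=0$. By
the classification of surfaces, $E$ is then a rational combination of fibres
of an elliptic fibration. It is a sum of whole fibres because $\cO_E(E)$ is
trivial.

A general fibre is not rational, and it has degree at most $k$. So $k=2$, the
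divisor $E$ is a single fibre, and the general fibre is a double cover of a
line in $Y$. Hence $\iota$ preserves every fibre, and the trivialisation of
$\cO_E(E)$ is invariant. This is a contradiction.
\end{proof}

From now on $S$ denotes the minimal model, and $\bar S$ denotes the surface
obtained by contracting the $(-2)$-curves orthogonal to $H$. By
(\ref{adjoint}), $B$ is a complete linear system on $S$ or on $S/\iota$.

\section{The Jacobian case}\label{jacobian}

\begin{theorem}\label{smooth}
If $\cU$ is trivial and $n$ is sufficiently large, then $\bar S$ is smooth.
\end{theorem}

Suppose not. Then $S$ is a $\Kthree$ surface, and $Y=\bar S$ by \cite{SD}. The
discriminant consists of $Y^\vee$ and of the hyperplanes dual to the singular
points. A point of type $D$ or $E$ would give a starred Kodaira type along its
hyperplane. So the singular points have types $A_{k_1},\dots,A_{k_m}$.

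Since $T$ contains no Hodge classes, $\bar S$ has Picard rank~$1$. The root
lattice has bounded discriminant, so every curve on $\bar S$ has degree at
least $c\sqrt{H^2}$, for an absolute constant $c>0$. Let $\Xi$ be the sum of
the exceptional curves and fix $j\ge1$. For large $n$, the Hodge index theorem
shows that $H-j\Xi$ has large degree on all elliptic curves and on all
non-exceptional $(-2)$-curves. So $H-j\Xi$ is big and free, and has no higher
cohomology \cite{SD}. In particular $|H|$ generates jets of any given order at
the singular points. Moreover, a general section through all of them is
irreducible, with a node at each one and no other singularity.

\begin{lemma}\label{onecomp}
The general fibre of $\pi$ over a hyperplane $\Pi\subset\Delta$ is
irreducible.
\end{lemma}
\begin{proof}
Consider the lines $l$ in a general plane $P$ that are transversal to
$\Delta$. By (\ref{prime}), their monodromy is transitive on the components of
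the fibre over $l\cap\Pi$. It is generated by meridians $g$ around lines $l_0$
that are tangent to $\Delta$ at a point $x$, or pass through a singular point
$x$ of $\Delta\cap P$. It is enough to show that each $g$ fixes every
component met by a topological section $s$. This is clear if $x\notin\Pi$.

If $x\in\Pi$ then $g$ acts trivially on $T\oplus R$, because the branch curve
of $q$ contains no line. So $gs-s$ is torsion in $H^1(l^\circ,\Lambda)$. It
also vanishes outside a small disc around $x$. By Lemma~\ref{irreducible},
applied to $l_0$, there are no invariants in $\cV$ on the complement of that
disc. So both on $l^\circ$ and on this complement, torsion classes are the
same as invariant elements of $\Lambda\otimes\QQ/\ZZ$. Restriction is
therefore injective on torsion, and $gs-s=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Identify $\Lambda_\QQ$ with $H_1(C,\QQ)$ for a smooth $C\in|H|$. The vanishing
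cycles $v$ belonging to $Y^\vee$ form one orbit up to sign, and we scale the
identification so that they are primitive in $\Lambda$. The monodromy $g$
belonging to a point of type $A_k$ is the $(k+1)$-st power of the Dehn twist
about a cycle $u$.

There is a $v$ with $\langle u,v\rangle=\pm1$. To see this, cut $xy=z^{k+1}$
by $x+y=2\phi(z)$. This gives the curve $w^2=\phi(z)^2-z^{k+1}$. If $k>1$ take
$\phi=az-c$ with $a>0$ small, and if $k=1$ take $\phi=az-z^2-c$ with $a$
slightly greater than $1$. Terms of high order do not affect these families,
so they can be realised in $|H|$. For very small $c>0$ there are three small
positive branch points $z_1<z_2<z_3$. As $c\to0$ the first two collide, giving
$u$. As $c$ increases the last two collide, giving $v$.

Applying the twist about $v$, we see that $\Lambda\cap\QQ u\subset\ZZ u$. So
$\Lambda\subset H_1(C,\ZZ)$ by Proposition~\ref{test}(i), and
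$(g-1)\Lambda=(k+1)\ZZ u$. This group is saturated in $\Lambda$, by
Lemma~\ref{onecomp} and (F4). Thus $\Lambda$ is generated by the cycles $v$
and $(k+1)u$. These are the vanishing cycles of a general pencil on the smooth
locus $\bar S^{\rm reg}$, so
$$
\Lambda=\ker\bigl(H_1(C,\ZZ)\to H_1(\bar S^{\rm reg},\ZZ)\bigr).
$$

Now apply Proposition~\ref{test}(ii) at a general section through all the
singular points. Its vanishing cycles $u_1,\dots,u_m$ are independent, and we
obtain
$$
\Lambda\cap\bigoplus_i\QQ u_i=\bigoplus_i(k_i+1)\ZZ u_i .
$$
So $H_1(\bar S^{\rm reg},\ZZ)$ has order at least $\prod(k_i+1)$. But this
group is dual to the quotient of the primitive hull of the root lattice by the
root lattice. That quotient is an isotropic subgroup of the discriminant
group, so its order is at most $\prod(k_i+1)^{1/2}$. This is a contradiction.
\end{proof}

\section{The Prym case}\label{prym}

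\begin{theorem}\label{noprym}
If $n$ is sufficiently large then $\cU$ is trivial.
\end{theorem}

Suppose that $\cU$ is not trivial. The involution $\iota$ is antisymplectic,
so $Z=S/\iota$ is smooth, and so is the branch curve $D\subset Z$, which may
be empty. We have $B=|C|$ for a free linear system on $Z$ that defines a
birational map. We write $\widetilde C$ for the preimage in $S$ of a curve
$C$. Then $\Lambda_\QQ$ is the variable anti-invariant part of
$H_1(\widetilde C,\QQ)$.

Call a point of $Z\setminus D$ \emph{ordinary} if $|C|$ is an immersion there.
A node at an ordinary point gives a vanishing cycle $v=a-\iota a$. These
cycles belong to $Y^\vee$ and form one orbit up to sign. We scale $\Lambda$ so
that they are primitive in it. A simple tangency of $C$ with a component of
$D$ gives a vanishing cycle $w$, the lift of an arc joining two branch points.

\subsection{The forbidden curves}

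\begin{lemma}\label{forbidden}
No curve $C_x\in|C|$ has both of the following properties.
\begin{itemize}
\item[\rm(i)] It has two components $C_1$ and $C_2$ of multiplicity~$1$, with
$\widetilde C_1$ and $\widetilde C_2$ irreducible, which meet in a node of
$C_x$ at an ordinary point.
\item[\rm(ii)] The normalisation of $\widetilde C_1$ is cut into two halves,
exchanged by $\iota$, along a cycle $\beta$ in the smooth locus of
$\widetilde C_x$. On nearby smooth curves an odd multiple of $\beta$ lies
in~$\Lambda$.
\end{itemize}
\end{lemma}
\begin{proof}
Remove from the normalisation of $\widetilde C_1$ small discs around the
points over the singular locus of $\widetilde C_x$. What remains embeds in a
nearby smooth curve. There $\beta$ is homologous to the sum of the boundary
circles in one half. Take an arc through $x$ along which the curves have
semistable reduction, and let $g$ be its monodromy. Each boundary circle is
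either trivial or a vanishing cycle of the semistable model. So an odd
multiple of $\beta$ lies in $\Lambda(g)$.

Let $y$ and $\iota y$ be the points over the node in (i), and let $v$ be the
vanishing cycle of that node. Choose a loop $c$ that passes from
$\widetilde C_1$ to $\widetilde C_2$ through the neck at $y$, returns through
the neck at $\iota y$, and otherwise avoids the singular locus. Then
$\langle c,v\rangle=\pm2$. Exactly one of $y$ and $\iota y$ lies in each half,
so $\langle c,\beta\rangle=\pm1$.

A meridian $g'$ in a small ball $U$ around $x$ fixes $v$ and changes $c$ by a
multiple of $v$. If this multiple is zero then $c$ is orthogonal to
$\Lambda(g')$. Otherwise $g'$ is not semisimple, and $\Lambda(g')=\ZZ v$ by
(F4). Hence $\langle c,\Van_U\rangle\subset2\ZZ$, which contradicts
Proposition~\ref{test}(ii).
\end{proof}

We shall construct such curves by deforming from special surfaces. Let $\cM$
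be the family of deformations of $(S,\iota)$ on which $\NS(S)$ stays
algebraic. Its period domain is that of $T$. Since $X$ is very general, so is
$S$ in $\cM$.

\begin{lemma}\label{deform}
Let $S_0\in\cM$ contain a smooth irreducible curve $C'$ whose class has
non-zero projection to $T$. Suppose that $C'$ meets $\iota C'$ transversally
at a point $y$. Glue $C'$ to $\iota C'$ at $y$ and $\iota y$ only. Then the
map from this nodal curve to $S_0$ deforms equivariantly to all nearby members
of $\cM$. On a very general one the curve becomes smooth, and the vanishing
cycle $\beta$ of this smoothing cuts it into two halves exchanged by~$\iota$.
\end{lemma}
\begin{proof}
The map is unramified, and its normal bundle is $\omega\otimes K_{S_0}^{-1}$,
where $\omega$ is the dualising sheaf. So $H^1$ of the normal bundle is
one-dimensional, and $\iota$ acts on it by $-1$. Equivariant deformations are
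therefore unobstructed, relative to $\cM$. The class of $C'$ is not algebraic
on a very general member, so the nodes, which form one orbit, are smoothed.
\end{proof}

Let $C_1$ be the image in $Z$ of the smoothed curve. Suppose we complete it to
a member of $|C|$ by adding a divisor that moves in the family and avoids $y$.
If $y$ lies over an ordinary point then $\beta$ is one of the cycles $v$, so
$\beta\in\Lambda$. If $y$ lies over a component of $D$ then $\beta$ is one of
the cycles $w$ for that component. Such configurations vary in algebraic
families, which are generically topologically trivial. So if they exist on the
very general members near $S_0$, they exist on every very general member
of~$\cM$.

\subsection{Reduction to three cases}

Suppose that Theorem~\ref{noprym} fails for a sequence of fibrations with
$n\to\infty$. The anti-invariant part of $H^2(\bar S,\QQ)$ is $T$. So $\NS(S)$
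is the primitive hull of the invariant lattice and a root lattice, and there
are only finitely many families $\cM$. We may assume that $\cM$ is fixed.

By the cone theorem for the pair $(Z,\frac12D)$ \cite{To}, the nef effective
cone of $Z$ has a rational polyhedral fundamental domain for the automorphisms
of the pair. The integral classes in this domain form a finitely generated
monoid. After passing to a subsequence, our linear systems therefore have
classes
$$
C=C^{(0)}+\sum_jk_jA_j ,
$$
where $C^{(0)}$ is the first of them, the $A_j$ are fixed free classes, and
every $k_j\to\infty$. If $S$ is abelian, translations allow us to replace $C$
by any algebraically equivalent line bundle.

Either $A=\sum A_j$ is big, or all the $A_j$ are multiples of the fibre $f$ of
a fibration of $Z$. In the second case the fibration comes from a genus~$1$
fibration of $S$. If $\iota$ preserves its fibres then $f$ is rational and
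$Df=4$. Otherwise $f$ has genus~$1$, and $Cf\ge3$ because $|C|$ is birational.
For large $n$, all points of a smooth fibre outside $D$ are ordinary. We shall
distinguish the three cases: $A$ big, $Cf\ge2$, and $Cf=1$. The last needs an
extra argument.

\begin{lemma}\label{ruled}
If $Cf=1$ and $n$ is large, then for some horizontal component $D_0$ of $D$ an
odd multiple of the cycle $w$ lies in $\Lambda$.
\end{lemma}
\begin{proof}
Here $\widetilde Y$ is a $\PP^1$-bundle, the curves $C$ are sections, and
$\bar S$ is a double cover of $\widetilde Y$. Its singularities have type $A$,
because starred Kodaira types do not occur. There are three kinds of component
of $\Delta$.
\begin{itemize}
\item[---] Along $Y^\vee$ the curve $C$ contains a fibre. Here $v=2a$, and the
monodromy is $\lambda\mapsto\lambda+\langle\lambda,a\rangle v$. The cycle $a$
is a sum of lifts of two arcs, whose ends are the four branch points on that
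fibre.
\item[---] Along the dual of a horizontal component of $D$, the monodromy is
the twist about $w$.
\item[---] Along the dual of a singular point, it is a power of the twist
about the lift $u$ of an arc. At least one end of this arc is on a horizontal
component.
\end{itemize}
Modulo $2$, the intersection number of the lifts of two arcs is the number of
their common ends. Any two of the many branch points on one horizontal
component are the ends of some $w$. So each $w$ has odd intersection with some
$a$, and each $u$ has odd intersection with some $w$.

Suppose that the lemma is false. Applying the monodromy, we find that any
rational multiple of $w$ in $\Lambda$ has coefficient in $\ZZ_{(2)}$, and
hence in $2\ZZ_{(2)}$. The same then follows for $u$. By
Proposition~\ref{test}(i) there is an odd integer $N$ such that multiplication
by $N/2$ defines a map $j\colon\Lambda\to H_1(\widetilde C,\ZZ)$. Along
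$Y^\vee$ the group $\Phi$ is cyclic of even order, and $j$ identifies
$\Phi/2\Phi$ with $\ZZ a/2\ZZ a$. The components of the fibres of $\pi$, taken
modulo $2\Phi$, form a double cover of an open subset of $Y^\vee$. It is
connected, by (\ref{prime}). We shall show that it is trivial.

Let $l$ be a general line, and let $S_l$ be the blow-up of $S$ in the base
points of the pencil $l$. The exceptional curves come in pairs $e_k$ and
$e_k'=\iota e_k$. The fibre through the $k$-th pair lies in the member over
one point $x_k\in l\cap Y^\vee$, and its strict transform has class
$\widetilde f-e_k-e_k'$.

Let $s$ and $s'$ be topological sections. The class $j(s-s')$ is torsion near
each singular fibre, and the first homology of each fibre is torsion-free. So
it lifts to a class $\gamma\in H^2(S_l,\ZZ)$ of degree~$0$ on the fibres. The
components met by $s$ and $s'$ at $x_k$ differ, in $\Phi/2\Phi$, by
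$\gamma\cdot(\widetilde f-e_k-e'_k)$. Put
$$
n_k(s)=j(s-s_0)\cdot(e_k-e_k') ,
$$
where $s_0$ is the fixed point of Section~\ref{fibrations}.

The number $n_k(s)$ is an integer. Indeed, let $l$ go round a pencil whose
$k$-th base point lies on a horizontal component of $D$. The monodromy $g$
acts as the reflection in $e_k-e_k'$, so $j(gs-s)=n_k(s)(e_k-e_k')$. On the
other hand, $j(gs-s)$ is an integral class supported over a disc containing
just two nodal fibres. Modulo the fibre, such classes are generated by
$e_k-e_k'$.

Now take the component met by $s$ at $x_k$, and shift it by $n_k(s)$ in
$\Phi/2\Phi$. If we change $s$, the result changes by
$\gamma\cdot\widetilde f$, which does not depend on $k$. So we have a
canonical bijection between the fibres of the double cover over $x_1$ and over
$x_2$. A general pair of points of $Y^\vee$ spans a general line. Hence the
double cover is trivial, which is a contradiction.
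\end{proof}

\subsection{Construction of the curves}

\begin{proof}[Proof of Theorem~\ref{noprym}]
In each case we construct, for all large $n$ in our sequence, a curve
forbidden by Lemma~\ref{forbidden}. We use the density of Noether--Lefschetz
loci in $\cM$ in the following form. Given an integral cohomology class, we
can add a class in $T\cap H^2(S,\ZZ)$ so that the sum has non-zero projection
to $T$ and is algebraic on some $S_0\in\cM$ as close to $S$ as we like.
\medskip

\noindent{\bf Case I.} Suppose that $A$ is big.
\smallskip

Choose $S_0$ so close to $S$ that $A$ remains free and contracts no new
curves. Take a sufficiently ample line bundle on $S_0$ with non-zero
projection to $T$. Let $C'$ be a general member through $y$ and $\iota y$,
where $y$ is a general point. Lemma~\ref{deform} gives $C_1$, with
$\beta\in\Lambda$. Let $C_2$ be a general very ample curve on the quotient
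surface. For large $n$, the class $C-C_1-C_2$ is the sum of a fixed effective
divisor contracted by $A$ and a very ample class without higher cohomology.
Both move in the family. A general member avoids $y$ and an ordinary point of
$C_1\cap C_2$. This gives the forbidden curve.
\medskip

In the other two cases, start with a cohomology class of degree~$1$ on the
fibres of the genus~$1$ fibration of $S$. Choose $S_0$ so close to $S$ that
the fibration persists and has no new fibre components. It then has a section
$\Sigma$ with non-zero projection to $T$. The section $Q=\Sigma-\iota\Sigma$
of the Jacobian fibration satisfies $\iota Q=-Q$, and no non-zero multiple of
it is constant. By Manin's theorem of the kernel \cite{Mn}, the coordinates of
$Q$ with respect to a basis of periods are not locally constant. So they
define a local diffeomorphism at a general point of the base. Consequently,
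given a local section over any disc in the base, $kQ$ meets it transversally
for all large $k$.
\medskip

\noindent{\bf Case II.} Suppose that $Cf\ge2$.
\smallskip

If $f$ has genus $1$, put $C'=\Sigma+kQ$. Then $\iota C'=\iota\Sigma-kQ$. If
$f$ is rational, choose a section $\Gamma$ of the ruling whose preimage
$\widetilde\Gamma$ is smooth and irreducible, and let $C'$ be the translate
$\widetilde\Gamma+kQ$. Then $\iota C'=\widetilde\Gamma-kQ$. In both cases $C'$
has non-zero projection to $T$. For large $k$ it meets $\iota C'$
transversally at a point $y$ of a smooth fibre, not over $D$.
Lemma~\ref{deform} gives a curve $C_1$ with $C_1f=2$ and $\beta\in\Lambda$.

If $Cf=2$, let $C_2$ be a general fibre. If $Cf>2$, choose on $S_0/\iota$ a
horizontal curve $C_2$ with irreducible preimage, such that $C_1+C_2\sim C$ on
the generic fibre. If $C-C_1$ moves on the generic fibre, this is possible by
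Hilbert's irreducibility theorem. Otherwise $f$ has genus~$1$ and $C_2$ is a
section, whose preimage is isomorphic to the base of the fibration of $S_0$.
The class of $C_1$ on the generic fibre does not depend on $k$. So we may
choose $C_2$ first, and then take $k$ so large that $C_1$ meets it
transversally at an ordinary point.

In either case the restriction of $C-C_1$ to the generic fibre is effective,
and formation of its direct image commutes with base change at the smooth
fibres. For large $n$ we can therefore complete $C_1+C_2$ by vertical curves
to a member of $|C|$ that moves in the family. We can do so without using the
fibres through $y$ and through the chosen point of $C_1\cap C_2$. This gives
the forbidden curve.
\medskip

\noindent{\bf Case III.} Suppose that $Cf=1$.
\smallskip

Passing to a subsequence, we may assume that the component $D_0$ of
Lemma~\ref{ruled} is fixed. Put $C'=\Sigma+kQ$. For large $k$ it meets the
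fixed curve over $D_0$ transversally at a point $y$ of a smooth fibre. So it
also meets $\iota C'$ transversally at $y$. Lemma~\ref{deform} gives a section
$C_1$ for which $\beta$ is a cycle $w$ belonging to $D_0$. Hence an odd
multiple of $\beta$ lies in $\Lambda$. We take a general fibre for $C_2$ and
complete as in Case~II.
\end{proof}

We can now prove Theorem~\ref{fibred}. Replace $X$ by a very general
projective deformation, as in Section~\ref{fibrations}, and let $n$ be large.
Proposition~\ref{dualsurface} and Theorem~\ref{K3ab} attach to it a $\Kthree$
or abelian surface $S$. By Theorem~\ref{noprym} the local system $\cU$ is
trivial, and by Theorem~\ref{smooth} no curve on $S$ is contracted. So $T$ is
the whole primitive cohomology of $S$, which has rank at least $5$. Therefore
$b_2(X)=\rank T+2\ge7$. Theorem~\ref{main} follows as explained in the
introduction.

\begin{thebibliography}{GHS2}

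\bibitem[ASF]{ASF} E.~Arbarello, G.~Sacc\`a, A.~Ferretti, \emph{Relative Prym
varieties associated to the double cover of an Enriques surface.}
J. Differential Geom. {\bf 100} (2015).

\bibitem[Ba]{Ba} B.~Bakker, \emph{A short proof of a conjecture of
Matsushita.} Adv. Math. (2025).

\bibitem[Be]{Be} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la
premi\`ere classe de Chern est nulle.} J. Differential Geom. {\bf 18} (1983).

\bibitem[Br]{Br} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e
projective, th\'eorie de Lefschetz, transformations de Fourier et sommes
trigonom\'etriques.} Ast\'erisque {\bf 140--141} (1986).

\bibitem[BG]{BG} R.-O.~Buchweitz, G.-M.~Greuel, \emph{The Milnor number and
deformations of complex curve singularities.} Invent. Math. {\bf 58} (1980).

\bibitem[EMq]{EMq} P.~Engel, L.~Marquand, \emph{Classification of
hyperk\"ahler manifolds.} In: Report on the first Jane Street Math+AI
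Workshop, arXiv:2612.50916.

\bibitem[EM]{EM} P.~Engel, M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture.}
arXiv:2610.12277.

\bibitem[FWZ]{FWZ} J.~Fu, S.~Wang, Z.~Zheng, \emph{A linear bound for the
second Betti number of hyperk\"ahler manifolds.} arXiv:2611.39840.

\bibitem[GHS1]{GHS1} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, \emph{The Kodaira
dimension of the moduli of K3 surfaces.} Invent. Math. {\bf 169} (2007).

\bibitem[GHS2]{GHS2} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, \emph{Moduli
spaces of irreducible symplectic manifolds.} Compos. Math. {\bf 146} (2010).

\bibitem[Gu]{Gu} D.~Guan, \emph{On the Betti numbers of irreducible compact
hyperk\"ahler manifolds of complex dimension four.} Math. Res. Lett. {\bf 8}
(2001).

\bibitem[GS]{GS} R.~Guralnick, J.~Saxl, \emph{Generation of finite almost
simple groups by conjugates.} J. Algebra {\bf 268} (2003).

\bibitem[HD]{HD} \emph{The second Betti number of hyperk\"ahler manifolds in
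high dimensions.} arXiv:2612.20935.

\bibitem[Hu]{Hu} J.~Hurtubise, \emph{Integrable systems and algebraic
surfaces.} Duke Math. J. {\bf 83} (1996).

\bibitem[Hw]{Hw} J.-M.~Hwang, \emph{Base manifolds for fibrations of
projective irreducible symplectic manifolds.} Invent. Math. {\bf 174} (2008).

\bibitem[HO]{HO} J.-M.~Hwang, K.~Oguiso, \emph{Characteristic foliation on the
discriminant hypersurface of a holomorphic Lagrangian fibration.}
Amer. J. Math. {\bf 131} (2009).

\bibitem[KV1]{KV1} L.~Kamenova, M.~Verbitsky, \emph{Pullbacks of hyperplane
sections for Lagrangian fibrations are primitive.} arXiv:1612.07378.

\bibitem[KV2]{KV2} L.~Kamenova, M.~Verbitsky, \emph{Lagrangian fibrations on
hyperk\"ahler manifolds have no multiple fibers in codimension one.}
arXiv:2609.14804.

\bibitem[Ki1]{Ki1} Y.-J.~Kim, \emph{The N\'eron model of a higher-dimensional
Lagrangian fibration.} arXiv:2410.21193.

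\bibitem[Ki2]{Ki2} Y.-J.~Kim, \emph{Multiplicity of codimension 1 fibers in
Lagrangian fibrations.} arXiv:2603.27283.

\bibitem[Mn]{Mn} Yu.I.~Manin, \emph{Rational points on algebraic curves over
function fields.} Izv. Akad. Nauk SSSR Ser. Mat. {\bf 27} (1963).

\bibitem[MT]{MT} D.~Markushevich, A.S.~Tikhomirov, \emph{New symplectic
V-manifolds of dimension four via the relative compactified Prymian.}
Internat. J. Math. {\bf 18} (2007).

\bibitem[Ma1]{Ma1} D.~Matsushita, \emph{Equidimensionality of Lagrangian
fibrations on holomorphic symplectic manifolds.} Math. Res. Lett. {\bf 7}
(2000).

\bibitem[Ma2]{Ma2} D.~Matsushita, \emph{Higher direct images of dualizing
sheaves of Lagrangian fibrations.} Amer. J. Math. {\bf 127} (2005).

\bibitem[Ma3]{Ma3} D.~Matsushita, \emph{On deformations of Lagrangian
fibrations.} In: K3 surfaces and their moduli, Progr. Math. {\bf 315} (2016).

\bibitem[OA1]{OA1} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture.}
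Preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Projective-space bases of Lagrangian
fibrations.} Preprint (2026), github.com/openai/math.

\bibitem[Re]{Re} I.~Reider, \emph{Vector bundles of rank 2 and linear systems
on algebraic surfaces.} Ann. of Math. {\bf 127} (1988).

\bibitem[SD]{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces.}
Amer. J. Math. {\bf 96} (1974).

\bibitem[Sa]{Sa} J.~Sawon, \emph{On Lagrangian fibrations by Jacobians I.}
arXiv:0803.1186.

\bibitem[To]{To} B.~Totaro, \emph{The cone conjecture for Calabi--Yau pairs in
dimension 2.} Duke Math. J. {\bf 154} (2010).

\bibitem[Ve]{Ve} M.~Verbitsky, \emph{Mapping class group and a global Torelli
theorem for hyperk\"ahler manifolds.} Duke Math. J. {\bf 162} (2013).

\end{thebibliography}

\end{document}
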